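\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\newtheorem{examples}[prop]{Examples}
\theoremstyle{remark}
\newtheorem{Remarks}[prop]{Remarks}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\dbar{\bar\partial}
\def\eps{\varepsilon}
\begin{document}

\title[Symplectic manifolds up to branched covering]
{A topological classification of symplectic manifolds up to branched covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two cohomologous integral symplectic forms on a closed manifold, with homotopic
almost-complex structures, are shown to have symplectomorphic double covers,
branched along Donaldson hypersurfaces of any sufficiently divisible degree.
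This holds in every dimension, and extends to distinct manifolds that are
suitably bordant. For example, it applies to any two simply connected symplectic
4-manifolds that are homeomorphic by a map preserving the first Chern class and
the integral symplectic class. It follows that closed integral symplectic
manifolds are completely classified, up to iterated cyclic branched covering, by
algebraic topology.
\end{abstract}

\maketitle

\section{Introduction}

On an open manifold, a symplectic form is determined up to homotopy by its
cohomology class and its almost-complex structure \cite{Gr}. On closed manifolds
these formal invariants are far from sufficient. McDuff \cite{Mc} found
cohomologous forms that are joined by a deformation but are not isotopic, and
Fintushel and Stern \cite{FS} found infinitely many nondiffeomorphic symplectic
manifolds homeomorphic to the K3 surface. Gompf \cite{G2} proposed to describe
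the closed case by topological objects, called hyperpencils, taken modulo a
conjectural equivalence relation. Such a description would retain the full
complexity of these examples. Differential topology suggests a second kind of
answer. By theorems of Wall \cite{W} and Kreck \cite{K1}, the classification of
smooth $2n$-manifolds reduces to bordism theory once one allows connected sums
with $S^n\times S^n$. We prove a theorem of this second kind for symplectic
manifolds of all dimensions, in which the stabilization is a single double
branched covering.

The operation is familiar from algebraic geometry. If $L$ is an ample line bundle
on a projective manifold $X$, and $s$ is a generic section of $L^k$, then for each
divisor $d$ of $k$ the equation $z^d=s$ defines a $d$-fold cyclic cover of $X$.
For a closed symplectic manifold with $[\omega]=c_1(L)$, the sections of Donaldson
\cite{D1} play the same role. By Auroux \cite{A1} they are asymptotically unique.
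Thus their zero sets $\Sigma_k(X)$ and the associated covers $X[k,d]$ are closed
symplectic manifolds canonically attached to $X$, for large $k$. We call two
manifolds \emph{commensurable} if they become isomorphic after the same finite
sequence of such coverings. A \emph{common $r$-model} for two manifolds is a
finite complex $Z$ receiving $r$-connected maps from both, such that their stable
complex tangent bundles and line bundles $L$ are pulled back from the same two
bundles on $Z$. Our Main Theorem~\ref{main} implies the following.

\begin{thm}\label{intro}
Let $(X_0,\omega_0)$ and $(X_1,\omega_1)$ be closed, connected, integral
symplectic $2n$-manifolds, with chosen line bundles $L$.
\begin{itemize}
\item[(a)] Suppose that $X_0=X_1$, that the line bundles agree, and that the
almost-complex structures are homotopic. Then the double covers $X_0[k,2]$ and
$X_1[k,2]$ are symplectomorphic for all sufficiently divisible $k$. The same
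holds whenever $X_0$ and $X_1$ are bordant over a common $n$-model.
\item[(b)] The manifolds are commensurable if and only if their fundamental
classes agree in the rational homology of some common $n$-model.
\item[(c)] For $n\ge2$, the hypersurfaces $\Sigma_k(X_0)$ and $\Sigma_k(X_1)$ are
isomorphic for all sufficiently divisible $k$ if and only if the Poincar\'e duals
of $[\omega_0]$ and $[\omega_1]$ agree in the rational homology of some common
$(n-1)$-model.
\end{itemize}
\end{thm}

Part (a) is the central statement, and the others are derived from it and its
analog for $d>2$. It is a uniqueness $h$-principle for closed symplectic
manifolds, with no restriction on the dimension or the fundamental group. Whatever
distinguishes two formally equivalent forms is lost in a double cover, and the
examples above show that the degree 2 cannot be lowered. In dimension 4 the
conclusion is already significant for the underlying smooth manifolds.

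\begin{cor}\label{four}
Let $X_0,X_1$ be closed, simply connected, integral symplectic 4-manifolds.
Suppose some isometry of their intersection forms preserves $c_1$ and $[\omega]$.
Then $X_0[k,2]$ and $X_1[k,2]$ are symplectomorphic, and in particular
diffeomorphic, for all sufficiently divisible $k$.
\end{cor}

\noindent
Part (c) shows that the fibers of Donaldson's pencils, in sufficiently divisible
degree, see only the algebraic topology of the ambient manifold. Since their
complements are Weinstein \cite{Gi}, it also shows that two formally equivalent
integral symplectic manifolds differ by the replacement of one Weinstein domain.
We do not settle the conjecture of \cite{G2} on the equivalence relation for
hyperpencils, which concerns the finer classification up to isotopy, nor do we
decide which formal data are realized by symplectic forms.

The closest earlier result is due to Auroux \cite{A3}: two integral symplectic
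4-manifolds with the same numbers $c_1^2$, $c_2$, $c_1\cdot[\omega]$ and
$[\omega]^2$ become symplectomorphic after sufficiently many blowups and fiber
sums with a universal Lefschetz fibration. That proof rests on a presentation of
the mapping class group of a surface, so it is confined to dimension 4. In special
cases no stabilization is needed, as was recently shown for Horikawa surfaces
\cite{AAK}. In higher dimensions, Lazarev \cite{L} showed that formally equivalent
Weinstein domains have a common enlargement. Our Lemma~\ref{stab} is a statement
in the same spirit, relative to the boundary. The bordism formalism is that of
Kreck \cite{K1}.

The proof is by induction on $n$. The inductive hypothesis shows that $X_0$ and
$X_1$ share a Donaldson hypersurface, so they differ only in its Weinstein
complements $W_0$ and $W_1$. Using the partial open books of Honda and Huang
\cite{HH}, we find a Weinstein cobordism $C$ with $W_0\cup C\cong W_1\cup C$ rel
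boundary. If $C$ could be embedded in $X_0$ outside $W_0$, the two manifolds would
be symplectomorphic. The $h$-principle only provides an immersion, with finitely
many Lagrangian double points. However, the branch locus can be chosen to avoid
this immersion and to link the loop at each double point an odd number of times.
Then $C$ embeds in the double cover, where it can be used to exchange the two
copies of $W_0$ for copies of $W_1$, one at a time.

A map is \emph{$r$-connected} if it induces isomorphisms on $\pi_i$ for $i<r$ and
a surjection on $\pi_r$. A statement holds for \emph{sufficiently divisible} $k$
if it holds for all positive multiples of some integer. We write $I=[0,1]$ and
measure angles in $\R/\Z$. For Weinstein domains and cobordisms we follow
\cite{CE}.

\section{The main theorem}

We begin with the sections that are used for branching.

\begin{de}
A \emph{polarized manifold} is a symplectic manifold $(X,\omega)$ with a Hermitian
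line bundle $L$ and a unitary connection of curvature $-2\pi i\omega$. An
\emph{isomorphism} is a symplectomorphism covered by an isomorphism of line
bundles. A section of $L^k$ is \emph{symplectic} if it vanishes transversely along
a symplectic submanifold, and its derivative preserves the orientation of the
symplectic normal bundle.
\end{de}

\noindent
By Moser's argument, applied to the connection forms on the circle bundle, an
isomorphism of closed polarized manifolds can be deformed to preserve the
connections.

Choose a compatible almost-complex structure, with metric $g$, and measure
tensors with $g_k=kg$. A sequence of sections $s_k$ of $L^k$ is
\emph{asymptotically holomorphic} if each covariant derivative of $s_k$ is $O(1)$
and each covariant derivative of $\dbar s_k$ is $O(k^{-1/2})$, including those of
order zero. A sequence of sections of vector bundles is \emph{uniformly
transverse} if, for some $\eta>0$, the derivative has a right inverse of norm at
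most $\eta^{-1}$ wherever the section has norm at most $\eta$. Sections of $L^k$
with both properties are symplectic for large $k$. On a closed $X$ they exist
\cite{D1}, and any two such sequences are joined by paths of symplectic sections
for large $k$ \cite{A1}. We fix one sequence, and call any section joined to one
of its terms by such a path a \emph{Donaldson section}. Its zero set is the
polarized manifold $\Sigma_k(X)$. Statements about sufficiently divisible $k$ do
not depend on the sequence.

\begin{de}
Let $s$ be a Donaldson section of $L^k$ and let $d\ge2$ divide $k$. The
\emph{cyclic cover} $X[k,d]$ is the hypersurface $z^d=s$ in the total space of
$L^{k/d}$. If $\pi$ is its projection to $X$, we give it the symplectic form
$\pi^*\omega+\eps\,d\beta$ and the line bundle $\pi^*L$. Here $\beta$ is a 1-form
with $d\beta$ positive on the complex lines $\ker d\pi$ along the ramification
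locus, and $\eps>0$ is small.
\end{de}

\noindent
This construction is standard (\cite{Gr}, \cite{G1}). The condition on $\beta$ is
convex, so Moser's theorem shows that the result is unique up to isomorphism, and
unchanged by a homotopy of $s$ through symplectic sections. We can take $\beta$ to
be supported arbitrarily close to the ramification locus.

\begin{de}
A \emph{model} is a finite connected complex $Z$ with a stable complex vector
bundle $\tau$ and a line bundle $L$. A \emph{$Z$-structure} on a stably complex
manifold $M$ is a map $f:M\to Z$ with a stable complex isomorphism
$TM\cong f^*\tau$. If $M$ is polarized, it includes an identification of $f^*L$
with the given line bundle. The structure is \emph{$r$-connected} if $f$ is. We
write $\Omega_*(Z;\tau)$ for the resulting bordism groups. A bordism between two
polarized manifolds with $Z$-structures is \emph{cylindrical} if it is bordant rel
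boundary to the mapping cylinder of a symplectomorphism, with the product stable
complex structure and some $Z$-structure.
\end{de}

The ends of a cylindrical bordism are isomorphic, and composites and reverses of
cylindrical bordisms are cylindrical. If $M$ has a $Z$-structure, then the zero
set of a transverse section of $L^k$ has one for the bundle $\tau-L^k$, and the
associated $d$-fold cover has one for $\tau+L^{k/d}-L^k$. Now let $V$ be a bordism
over $Z$ from $X_0$ to $X_1$. Extending Donaldson sections from the ends, we
obtain bordisms $\Sigma_k(V)$ and $V[k,d]$. Up to bordism rel boundary and
composition with cylinders, these depend only on the bordism class of $V$ rel
boundary.

\begin{Remarks}\label{rem}
(a) For large $k$, the complement of $\Sigma_k(X)$ is Weinstein \cite{Gi}. Thus
$X$ is obtained from $\Sigma_k(X)$, up to homotopy, by attaching cells of
dimension at least $n$, and the inclusion is $(n-1)$-connected. The cover $X[k,d]$
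is obtained by attaching $d$ copies of each cell, so $\pi$ is $n$-connected. We
always take $k$ large enough for this to hold.
\smallskip

\noindent(b) The isomorphisms that we construct between covers are not required to
commute with the deck transformations. This freedom is essential to the proof.
\end{Remarks}

\begin{examples}\label{ex}
(a) If $\omega_0,\omega_1$ are forms on $X$ as in the first sentence of
Theorem~\ref{intro}(a), take $Z=X$ and $V=X\times I$, with the stable complex
structure given by the homotopy.
\smallskip

\noindent(b) In Corollary~\ref{four}, the isometry is realized by a smooth
$h$-cobordism $V$ (\cite{W}, \cite{K2}). Extend the stable complex structure and
line bundle of $X_0$ over $V$. They restrict to those of $X_1$, since
$\pi_i(SO/U)$ is $0,\Z,0,0$ for $i=1,2,3,4$, so that a stable complex structure on
a simply connected 4-manifold is determined by $c_1$. Thus $V$ is a bordism over
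$Z=X_0$, and the corollary follows from the theorem below. It applies, for
instance, to the manifolds of \cite{FS} obtained from the K3 surface using two
fibered knots of equal genus, when the same areas are used in the two symplectic
sums.
\smallskip

\noindent(c) For simply connected $X$, let $\Gamma\subset\Z^2$ be the image of
$(c_1,[\omega])$ on $H_2(X;\Z)$. Manifolds with the same $\Gamma$ have a common
2-model, namely a skeleton of $BSU\times K(\Gamma,2)$, and any common 2-model
forces the groups $\Gamma$ to agree. Hence in dimension 4, commensurability is
decided by $\Gamma$ and the numbers $c_1^2$, $c_2$, $c_1[\omega]$, $[\omega]^2$. In
dimension 6, the 4-manifolds $\Sigma_k(X)$ of sufficiently divisible degree are
determined by $\Gamma$ and the products of these four classes with $[\omega]$.
\end{examples}

We can now state the Main Theorem.

\begin{thm}\label{main}
Let $X_0,X_1$ be closed, connected, polarized $2n$-manifolds, $n\ge1$.
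\begin{itemize}
\item[a)] Suppose they have $n$-connected $Z$-structures, and $V$ is a bordism
between them over $Z$. Then there is an integer $k_0$ such that $V[k,d]$ is
cylindrical for every positive multiple $k$ of $k_0$ and every divisor $d\ge2$ of
$k$. In particular, $X_0[k,d]$ is isomorphic to $X_1[k,d]$.
\item[b)] They are commensurable if and only if they have $n$-connected
$Z$-structures, for some model $Z$, under which the fundamental classes have the
same image in $H_{2n}(Z;\Q)$. In that case two successive coverings suffice.
\item[c)] Let $n\ge2$. Then $\Sigma_k(X_0)$ and $\Sigma_k(X_1)$ are isomorphic for
all sufficiently divisible $k$ if and only if there are $(n-1)$-connected
$Z$-structures, for some model $Z$, under which the Poincar\'e duals of the
symplectic classes have the same image in $H_{2n-2}(Z;\Q)$.
\end{itemize}
\end{thm}

\section{Proof of the Main Theorem~\ref{main}}

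Our first tool is a method for keeping a Donaldson hypersurface away from a
Weinstein cobordism, while prescribing how the two are linked. To state it, we
need the standard neighborhood of a hypersurface.

A unit section $\sigma$ of $L^j$ determines a primitive $\lambda$ of $\omega$ by
$\nabla\sigma=-2\pi ij\lambda\otimes\sigma$. We write $v$ for its Liouville field.
The \emph{phase} of a section $s$ is $s/|s|$. Let $B$ be a closed polarized
manifold, and let $\alpha$ be the connection form on its circle bundle, with
period 1 and $d\alpha=\omega$. On the total space of $L^l\to B$, let $z$ be the
tautological section, with angle $\vartheta$, and set $p=\pi|z|^2$. The connection
form $\alpha+p(d\vartheta-l\alpha)$ polarizes the disk bundle
$\nu=\{p\le p_0\}$, for any $p_0<1/l$. The section $\sigma=z/|z|$ gives
\[
\lambda=(1-lp)(\alpha-d\vartheta/l),\qquad v=(p-1/l)\,\partial_p ,
\]
so $\partial\nu$ is concave.

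Giroux \cite{Gi} proves that for large $l$, a closed polarized $X$ has a Donaldson
section of $L^l$ whose phase defines a Weinstein structure on the complement of
its zero set $B$. Identify a small neighborhood of $B$ with $\nu$, using the
derivative of the section to identify the normal bundle with $L^l$ up to homotopy.
If $\vartheta'$ is the angle of the section, then
$dp(v)=p-\partial_\vartheta\vartheta'/l$, which is negative near $B$. This remains
true when we interpolate from $\vartheta'$ to $\vartheta$ by a cutoff function of
$p$. After shrinking $\nu$, we obtain a \emph{decomposition} $X=\nu\cup W$, in
which $\sigma$ extends over $W$ and makes it a Weinstein domain.

\begin{thm}\label{avoid}
For large multiples $k$ of $l$, there is a class of \emph{standard} sections of
$L^k$ over $\nu$. These are symplectic, have phase $\sigma^{k/l}$ near
$\partial\nu$, and are homotopic to each other through sections with these two
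properties. In each of the following situations, the conclusion holds for all
large $k$ for which it makes sense.
\begin{itemize}
\item[a)] If $s$ is a suitable Donaldson section on $B$ and $\eps$ is small, then
$z^{k/l}-\eps s$ is standard, after its phase is adjusted near $\partial\nu$. Its
zero set is $B[k,k/l]$.
\item[b)] If $X=\nu\cup W$ is a decomposition, then a standard section, extended
over $W$ with phase $\sigma^{k/l}$, is a Donaldson section.
\item[c)] Let $K\subset\nu$ be a Weinstein cobordism with $\partial_-K=\partial\nu$.
Suppose its Liouville form comes from a unit section $\sigma_K$ of $L^j$, where
$l\mid j$ and $\sigma_K=\sigma^{j/l}$ near $\partial\nu$. Let $\theta:K\to\R/\Z$
vanish near $\partial\nu$. Then some standard section is nowhere zero on $K$, with
phase $e^{2\pi i\theta}\sigma_K^{k/j}$ there.
\end{itemize}
\end{thm}

\noindent
Hypersurfaces avoiding an isotropic submanifold were constructed in \cite{AGM}.
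Our proof studies a quotient of two sections, as in the construction of Lefschetz
fibrations on Stein domains \cite{GP}, and corrects it at its critical points as
in \cite{D2} and \cite{Gi}.

\begin{proof}
We treat the cases together. Let $Q$ be $\nu$ or $X$, and let $K\subset Q$ be a
Weinstein cobordism with $\partial_-K=\partial Q$, equipped with $\sigma_K$ and
$\theta$. After a homotopy of $\sigma_K$ near the zeros of $v$, we can assume the
Weinstein structure $(\lambda,\phi)$ is the standard handle model near each zero
\cite[Chapter 12]{CE}. There is then a compatible $J$ on $Q$, flat near the zeros,
for which $v$ is the gradient of $\phi$. (Away from the zeros, this condition
determines $Jv$, and leaves a contractible choice on
$\xi=\ker d\phi\cap\ker\lambda$.) The form $\gamma=d\phi+i\lambda$ has type
$(1,0)$, so
\[
t_k=e^{-2\pi k\phi}\sigma_K^{k/j}
\]
is holomorphic on $K$, with $\nabla t_k=-2\pi k\gamma\,t_k$. For a section $s$ of
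$L^k$, put $\hat s=e^{-2\pi i\theta}s$ and $f=\hat s/t_k$. Then
\begin{equation}\label{df}
t_k\,\dbar f=\dbar\hat s,\qquad t_k\,\partial f=\partial\hat s+2\pi k\gamma\,\hat s.
\end{equation}
Away from the zeros of $v$, let $w=v/d\phi(v)$, so $\gamma(w)=1$, and define
\[
\Delta(s)=\Bigl(\partial\hat s|_\xi,\ \hat s+\frac{\partial\hat s(w)}{2\pi k}\Bigr).
\]
This is a section of a complex vector bundle of rank $n$, and its zeros are those
of $\partial f$. Since $|w|=O(k^{1/2})$ in the metric $g_k$, we have
$|\Delta(s)|\le c\,|t_k\partial f|$ outside any fixed neighborhood of the zeros of
$v$, with $c$ independent of $k$. If $s$ is asymptotically holomorphic, then
$\Delta(s)$ differs from $e^{-2\pi i\theta}(\partial s|_\xi,s)$ by $O(k^{-1/2})$,
together with its derivatives.

Fix $a<b$ such that $K^*=\phi^{-1}[a,b]$ avoids $\partial K$ and contains the
zeros of $v$ in its interior. If $Q=X$, take $a<\min\phi$. Call a sequence $s_k$
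\emph{prepared} if it has the following properties, where $O$ is a fixed
neighborhood of the zeros of $v$.
\begin{itemize}
\item[(1)] It is asymptotically holomorphic and uniformly transverse on $Q$.
\item[(2)] The section $\hat s_k$ is holomorphic near the closure of $O$, and
$\Delta(s_k)$ is uniformly transverse on a fixed neighborhood of $K^*-O$.
\item[(3)] We have $\dbar\hat s_k=0$ at each zero of $\Delta(s_k)$ in that
neighborhood.
\end{itemize}

Any asymptotically holomorphic sequence has an arbitrarily small perturbation that
is prepared. To see this, we use the transversality theorem of Auroux
\cite[Theorem 1.1]{A2}. On a compact manifold, possibly with boundary, it perturbs
such a sequence by an arbitrarily small amount in $C^2$ so that its holomorphic
1-jet is uniformly transverse to a given stratification. For us the
stratification is a single complex subbundle. We apply the theorem first to
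$\{s=0\}$ over $Q$, and then to $\{s=0,\ \partial s|_\xi=0\}$ over the complement
in $K$ of a small neighborhood of the zeros. The second perturbation is extended
using a fixed cutoff function, which preserves asymptotic holomorphicity. This
gives both transversality conditions. The remaining changes will be
$O(k^{-1/2})$ with all derivatives, so they will not disturb these conditions.

Near a zero of $v$, rescale the flat coordinates and cut $\hat s_k$ off by a fixed
function, to obtain a section $F(y)e^{-\pi|y|^2/2}$ over $\C^n$. Its Bergman
projection has the value $\int Fe^{-\pi|y|^2}$ at $0$. By the Cauchy integral
formula on complex lines, the mean of $F$ over the sphere of radius $r$ differs
from $F(0)$ by $O(k^{-1/2}re^{\pi r^2/2})$. So the projection changes the section
by $O(k^{-1/2})$ at $0$, and hence everywhere, by translation invariance. Elliptic
estimates give the same bound for derivatives. Splicing in the projection with a
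second fixed cutoff gives (2). The zeros of $\Delta(s_k)$ are now uniformly
separated. At each zero $x$, subtract from $\hat s_k$ the antilinear function
$\dbar\hat s_k(x)$, written in normal coordinates and cut off in a ball of small
fixed $g_k$-radius. This does not change $\hat s_k(x)$ or $\partial\hat s_k(x)$.
By transversality it creates no new zeros, so (3) holds.

For a prepared sequence, let $\rho$ be the minimum of 1 and the $g_k$-distance to
the zeros of $\Delta(s_k)$. On $K^*-O$, the quantity $|\Delta(s_k)|$ is bounded
below by a fixed multiple of $\rho$, whereas $|\dbar\hat s_k|=O(k^{-1/2}\rho)$.
On $O$, the function $f$ is holomorphic. By \eqref{df}, for large $k$,
\begin{equation}\label{quasi}
|\dbar f|\le\tfrac12|\partial f|\quad\text{on }K^*,
\end{equation}
and $f$ has only finitely many critical values on $K^*$. Let $\chi$ be a cutoff
function on $K$, equal to 1 where $\phi\le b$ and to 0 near $\partial_+K$. Consider
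the sections
\[
u_\mu=s_k+\mu\chi e^{2\pi i\theta}t_k,\qquad |\mu|=e^{2\pi kc},
\]
where the \emph{level} $c$ ranges over a fixed compact subinterval of $(a,b)$.
Where $\phi\le a$, the second term dominates and there are no zeros. Where
$\phi\ge b$, the second term is exponentially small in $C^1$, so $u_\mu$ is
symplectic by (1). On $K^*$ the zero set is $f^{-1}(-\mu)$, which is symplectic by
\eqref{quasi} unless $-\mu$ is a critical value. Thus $u_\mu$ is symplectic for
all $\mu$ in an annulus with finitely many points removed. This set is connected,
so \emph{the level can be moved freely by a homotopy through symplectic sections}.
On any fixed compact set where $\phi<c$, the ratio of $\mu^{-1}u_\mu$ to
$e^{2\pi i\theta}t_k$ is exponentially close to 1. So there we can adjust
$\mu^{-1}u_\mu$ to have phase $e^{2\pi i\theta}\sigma_K^{k/j}$, without changing
its zero set.

Define the standard sections by this construction, with $Q=\nu$, with $K$ a collar
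of $\partial\nu$, and with $\theta=0$. We check that different choices give
homotopic sections for large $k$. The data $(\phi,J,a,b)$ can be joined by a path,
and the two sequences by a path of asymptotically holomorphic sequences passing
through zero. The one-parameter transversality theorem \cite[Theorem 3.2]{A2}
arranges (1) and (2) along this path. The perturbation is small, so linear
interpolation restores the original endpoints. Now apply the correction at each
zero $x$, multiplied by the value at $x$ of a cutoff function equal to 1 near
$K^*$. This depends continuously on the parameter and vanishes at the endpoints.
We obtain a path of prepared sequences. At each parameter only finitely many
$\mu$ are excluded, and being symplectic is an open condition. So the two sections
are homotopic as required.

For (c), enlarge $K$ by a collar of $\partial_+K$. At a level close to
$\partial\nu$, the section is standard up to an exponentially small term. Move the
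level into the new collar. For (b), take $Q=X$, and let $K$ be the union of $W$
with a collar of $\partial\nu$. At a level in the collar we have an extended
standard section. At a level below $\min\phi$ we have an exponentially small
perturbation of $s_k$, which is a Donaldson section.

For (a), give $\nu$ the structure $J$ that is standard on the fibers and lifted
from $B$ on the horizontal distribution. On $K=\nu-B$, the field $v$ is the
gradient of $\phi=(p-l^{-1}\log p)/4\pi$, and $t_k$ is a constant multiple of
$z^{k/l}e^{-kp/2}$. Both $\xi$ and $w$ extend smoothly over $B$, so $\Delta$ does
too. Take an asymptotically holomorphic, uniformly transverse sequence on $B$, and
extend it over $\nu$ by multiplying by $e^{-kp/2}$. The extension is asymptotically
holomorphic. Perturb it slightly to a sequence $s_k$ that is prepared all the way
up to $B$. Since $s_k|B$ is still uniformly transverse, $|\Delta(s_k)|$ is bounded
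below within a fixed $g_k$-distance of $B$, so no corrections are needed there.
We can now take $\chi=1$ and let $|\mu|$ tend to infinity. (Along $B$ the section
$u_\mu$ has the same 1-jet as $s_k$.) For fixed $k$ and large $|\mu|$, all zeros
lie very close to $B$. There the lower bound on $|\Delta|$ persists along the
linear homotopy from $s_k$ to $e^{-kp/2}(s_k|B)$, so the sections stay symplectic
by \eqref{df}. At the end we have a nonzero multiple of $z^{k/l}-\eps s$, where
$s$ is a constant multiple of $s_k|B$. The symplectic form on its zero set is
$\pi^*\omega+d\bigl(p(d\vartheta-l\alpha)\bigr)$. The second term scales as
$\eps^{2l/k}$ and is positive on the fibers, so this is the form on $B[k,k/l]$.
\end{proof}

We need two further lemmas, which are proved in Section~\ref{lemmas}. Given a model
$Z$ and an integer $l$, let $Z'$ be the unit circle bundle of $L^l$ over $Z$, with
the bundles pulled back from $Z$. A $Z'$-structure is then a $Z$-structure together
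with a unit section $\sigma$ of $L^l$. For example, if $X=\nu\cup W$ has a
$Z$-structure, then $W$ has a $Z'$-structure.

\begin{lem}\label{stab}
Let $W_0,W_1$ be Weinstein domains with the same contact boundary $Y$, and let $U$
be a bordism over $Z'$ from $W_0$ to $W_1$ that is a product over $Y$. Then there
are a Weinstein cobordism $C$ with $\partial_-C=Y$, a $Z'$-structure on $C$
extending that on $Y$, and a symplectomorphism
\[
\Psi:W_0\cup C\to W_1\cup C
\]
equal to the identity near $\partial_+C$, such that $U\cup(C\times I)$ is bordant
over $Z'$, rel boundary, to the mapping cylinder of $\Psi$. Such a map $\Psi$ still
exists after any Weinstein homotopy of $C$ fixed near $Y$.
\end{lem}

\begin{lem}\label{imm}
Let $X=\nu\cup W$ have an $n$-connected $Z$-structure. Let $C$ be a Weinstein
cobordism with $\partial_-C=\partial W$, carrying a $Z'$-structure that extends
the one on $W$. After a Weinstein homotopy of $C$ fixed near $\partial W$, there
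are $K$, $\sigma_K$ and $\theta$ as in Theorem~\ref{avoid}(c), a symplectic
immersion $\iota:W\cup C\to W\cup K$ extending the identity of $W$, and a function
$h:W\cup C\to\R$, with the following properties. (We extend $\sigma_K$ and
$\theta$ over $W$ by $\sigma^{j/l}$ and $0$.)
\begin{itemize}
\item[(1)] Up to homotopy rel $W$, the map $\iota$ preserves the $Z$-structures
and pulls $\sigma_K$ back to $\sigma^{j/l}$.
\item[(2)] We have $h\equiv\theta\circ\iota$ mod $1$. Moreover, $h=0$ on $W$ and
$h=1$ on the rest of $\iota^{-1}(W)$.
\item[(3)] If $\iota(x)=\iota(x')$ and $x\ne x'$, then $h(x)-h(x')=\pm1$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{main}]
We prove (a) by induction on $n$. The first step is to show that $\Sigma_l(V)$ is
cylindrical for some arbitrarily large $l$. If $n=1$, it is an oriented 1-manifold
joining two finite sets of positive points. Its arcs therefore run from one end to
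the other, and its circles can be absorbed by connected sum, since $Z$ is
connected. As $\pi_1(SO/U)=0$, the arcs have the product stable complex structure.
If $n>1$, fix a large $m$ and decompositions of $X_0,X_1$ of degree $m$. Then
$V'=\Sigma_m(V)$ is a bordism between closed polarized $(2n-2)$-manifolds whose
structures are $(n-1)$-connected, by Remark~\ref{rem}(a). By induction,
$V'[l,l/m]$ is cylindrical for sufficiently divisible $l$. This cover is the zero
set of a section of $L^l$ over $V$, equal to $z^{l/m}-\eps s$ near $V'$. By
Theorem~\ref{avoid}(a) and (b), the section is a Donaldson section at both ends.
So $\Sigma_l(V)$ is cylindrical.

Choose decompositions of $X_0$ and $X_1$ of this degree $l$. Any bordism of
$\Sigma_l(V)$ rel boundary extends to one of $V$: attach the disk bundle of $L^l$
over the given bordism to $V\times I$, along a tubular neighborhood of
$\Sigma_l(V)\times\{1\}$. Thus we may assume that $\Sigma_l(V)$ is a cylinder
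$B\times I$. After adjusting the isomorphism of its ends to preserve the
connections, we have
\[
X_i=\nu\cup W_i,\qquad V=(\nu\times I)\cup U,
\]
with the same $\nu$ for $i=0,1$. Here $U$ is a bordism over $Z'$ between Weinstein
domains, as in Lemma~\ref{stab}. Let $C$ be given by that lemma. Apply
Lemma~\ref{imm} to $C$ in each $X_i$, obtaining $K_i$, $\theta_i$, $\iota_i$ and
$h_i$. By passing to powers, we can use the same $j$ for both. Let $k_0$ be a
multiple of $j^2$, large enough for Theorem~\ref{avoid} to apply to both sets of
data.

Now let $k_0\mid k$ and let $d\ge2$ divide $k$. Put $q=\gcd(d,k/j)$. Then $q\ge2$,
because every prime dividing $k$ also divides $k/j$. Let $\tilde\nu$ be the
$d$-fold cover of $\nu$ defined by a standard section, with $\beta$ supported near
the ramification locus. By Moser's theorem, a homotopy of standard sections
induces a symplectomorphism of these covers that is the identity near the
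boundary, so we may change the section at will. Extend it over $U$ by
$\sigma^{k/l}$. By Theorem~\ref{avoid}(b), the resulting cover of $V$ is $V[k,d]$.
Over $U$, the equation $z^d=\sigma^{k/l}$ splits into the $q$ equations
\begin{equation}\label{sheet}
z^{d/q}=e^{2\pi ir/q}\,\sigma^{k/lq},\qquad r=1,\dots,q .
\end{equation}
Each of these defines an unbranched covering of $Z'$, and hence of any manifold
with a $Z'$-structure. We denote it by a superscript $r$, taken mod $q$. Thus
\[
X_i[k,d]=\tilde\nu\cup W_i^1\cup\dots\cup W_i^q .
\]
For $0\le r\le q$, define the closed polarized manifold
\[
M_r=\tilde\nu\cup W_1^1\cup\dots\cup W_1^r\cup W_0^{r+1}\cup\dots\cup W_0^q .
\]
Then $M_0=X_0[k,d]$ and $M_q=X_1[k,d]$. The bordism $V[k,d]$ is the composite of
bordisms $V_r$ from $M_{r-1}$ to $M_r$, where $V_r$ is obtained from
$M_{r-1}\times I$ by replacing $W_0^r\times I$ with $U^r$. It suffices to show
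that each $V_r$ is cylindrical.

By Theorem~\ref{avoid}(c), we can choose the standard section to have phase
$e^{2\pi i\theta_0}\sigma_{K_0}^{k/j}$ on $K_0$. Over $W_0\cup K_0$ the cover then
consists of the $d$-th roots of this phase, and its symplectic form is
$\pi^*\omega$. Consider the pairs $(x,z)$, with $x\in W_0\cup C$ and $z$ in the
fiber of $L^{k/d}$ over $\iota_0(x)$, that satisfy
\begin{equation}\label{lift}
z^{d/q}=e^{2\pi i(r+h_0(x))/q}\,\sigma_{K_0}^{k/jq}.
\end{equation}
By Lemma~\ref{imm}(1), and the homotopy of $h_0$ to zero rel $W_0$, these pairs
form the covering $W_0^r\cup C^r$. Raising \eqref{lift} to the power $q$ shows
that $(x,z)\mapsto z$ is a symplectic immersion into $M_0$. It extends the
inclusion of $W_0^r$ and preserves the $Z$-structures up to homotopy rel $W_0^r$.
\emph{It is an embedding.} Indeed, if $(x,z)$ and $(x',z)$ have the same image,
then $h_0(x)\equiv h_0(x')$ mod $q$ by \eqref{lift}. Since $q\ge2$,
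Lemma~\ref{imm}(3) forces $x=x'$. By Lemma~\ref{imm}(2) and \eqref{sheet}, the
image lies in $\tilde\nu\cup W_0^r\cup W_0^{r+1}$.

For $r<q$, this union is contained in $M_{r-1}$. So $W_0^r\cup C^r$ embeds in
$M_{r-1}$, and replacing it by $W_1^r\cup C^r$ yields $M_r$. The map $\Psi$ of
Lemma~\ref{stab} lifts to these coverings, as does the bordism in that lemma,
because the coverings are pulled back from $Z'$. The lift of $\Psi$ is the identity
near the boundary, so it extends by the identity to a symplectomorphism
$M_{r-1}\to M_r$. The bordism $V_r$ is a product outside $U^r\cup(C^r\times I)$,
so it is cylindrical. For $r=q$, we argue from the other end. Using $\iota_1$, we
embed $W_1^q\cup C^q$ in $\tilde\nu\cup W_1^q\cup W_1^1\subset M_q$, and replacing
it by $W_0^q\cup C^q$ yields $M_{q-1}$. So $V_q$ is also cylindrical, and (a) is
proved.

For (b) and (c) we use the following observation. \emph{If two closed
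$2n$-manifolds with $Z$-structures have the same fundamental class in
$H_{2n}(Z;\Q)$, then for any $m$, their $(l/m)$-fold covers branched in degree $l$
are bordant for sufficiently divisible $l$.} By transversality,
\[
\Omega_{2n}(Z;\tau+L^m-L^l)\cong\Omega_{2n+2}\bigl(D(L^l),S(L^l);\tau+L^m\bigr),
\]
where $D$ and $S$ denote the disk and circle bundles. The power maps
$L^l\to L^{l'}$ make these groups a directed system, indexed by the multiples of
$m$. It begins with $\Omega_{2n}(Z;\tau)$, and sends the class of a manifold to the
classes of its covers. The Atiyah--Hirzebruch spectral sequences have $E^2$-term
$H_*(Z;\pi_*^s)$, on which a power map acts as multiplication by $l'/l$. Since the
positive stable stems are finite, the direct limit is $H_{2n}(Z;\Q)$. This proves
the observation.

Under the homological condition in (b), the covers $X_i[l,l]$ are therefore
bordant for some large $l$. Their structures are $n$-connected by
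Remark~\ref{rem}(a), so by (a) they have isomorphic double covers. Conversely,
suppose that $E$ is an iterated cover of both $X_0$ and $X_1$, with the same
sequence of pairs $(k,d)$. The maps $E\to X_i$ are $n$-connected and have the same
degree. Let $Z$ be their double mapping cylinder, so that each $X_i\to Z$ is
$n$-connected. The line bundles agree on $E$. So do the stable tangent bundles,
since both pull back to $TE-\sum(L^{k/d}-L^k)$. Thus $Z$ is a common model, in
which the fundamental classes agree rationally.

Under the homological condition in (c), the hypersurfaces $\Sigma_m(X_i)$ of a
fixed large degree have $(n-1)$-connected structures and the same rational
fundamental class. By the observation and Theorem~\ref{avoid}, the hypersurfaces
$\Sigma_l(X_i)\cong\Sigma_m(X_i)[l,l/m]$ are bordant for some large $l$. By (a),
the manifolds $\Sigma_k(X_i)\cong\Sigma_l(X_i)[k,k/l]$ are isomorphic for all
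sufficiently divisible $k$. Conversely, if the hypersurfaces are isomorphic for one
large $k$, take $Z$ to be the double mapping cylinder of their inclusions. These
are $(n-1)$-connected, both tangent bundles restrict to $T\Sigma_k+L^k$, and
$\Sigma_k$ is dual to $k[\omega]$ in each $X_i$.
\end{proof}

\section{Proofs of Lemmas \ref{stab} and \ref{imm}}\label{lemmas}

The proof of Lemma~\ref{stab} passes through contact topology in dimension $2n+1$.
We use the existence theorem for partial open books, due to Honda and Huang
\cite{HH} (see also \cite{BHH}, and \cite{HKM} for $n=1$), in the following form.
Let $U$ be a compact, connected contact manifold with convex boundary, whose
dividing set $Y$ splits $\partial U$ into Weinstein domains $W_0$ and $W_1$. Then
there are a Weinstein domain $F$ and a Weinstein cobordism $C$ from $Y$ to
$\partial F$ with the following properties. Up to deformation, $F$ is identified
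with both $W_0\cup C$ and $W_1\cup C$, the identifications agreeing near
$\partial F$. Moreover,
\begin{equation}\label{pob}
U=(F\times[0,1])\cup(C\times[1,2])\cup(\partial F\times D^2),
\end{equation}
with the contact structure supported in the usual way. Here $C\times\{1\}$ is glued
to the copy of $C$ in $F\times\{1\}=W_1\cup C$, and $C\times\{2\}$ to the copy in
$F\times\{0\}=W_0\cup C$. Equivalently, $U$ is built inward from its boundary by
attaching contact handles of index at most $n$, and then gluing in the handlebody
$F\times I$. Each of these contact handles attaches the same Weinstein handle to
$W_0$ and to $W_1$.

\begin{proof}[Proof of Lemma~\ref{stab}]
After surgery on 0-spheres, we can assume $U$ is connected. Near
$\partial U=W_0\cup(Y\times I)\cup W_1$, the form $dt+\lambda$ defines a contact
structure inducing the given stable complex structure. Since the map
$SO(2n+1)/U(n)\to SO/U$ is $(2n+1)$-connected, the stable complex structure on $U$
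comes from an almost-contact structure extending this germ. By the relative
existence theorem of Borman, Eliashberg and Murphy \cite{BEM} (or \cite{E} for
$n=1$), it is homotopic rel boundary to a contact structure. After rounding
corners, the boundary is convex with dividing set $Y$. Let $F$ and $C$ be as above,
and give $C$ the $Z'$-structure obtained by restriction from $U$.

A Liouville deformation induces an exact symplectomorphism of completions
\cite[Chapter 11]{CE}. So the two identifications with $F$ give a
symplectomorphism between the completions of $W_0\cup C$ and $W_1\cup C$ that is
the identity on their common cylindrical end, outside a compact set. Conjugate it
by the Liouville flows for a long time. It is then the identity near and beyond
$\partial_+C$, and restricts to the required $\Psi$. A Weinstein homotopy of $C$
fixed near $Y$ changes the two completions by the same symplectomorphism of their
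common part. So the same argument applies after such a homotopy.

By \eqref{pob}, the manifold $U\cup(C\times I)$ contains two copies of $C\times I$,
glued to each other along $Y\times I$. Together they form a fold in the boundary of
$C\times I\times I$. Attach this product along the fold, and absorb
$\partial F\times D^2$ into a collar. The result is a bordism rel boundary from
$U\cup(C\times I)$ to $F\times I$, which is the mapping cylinder of $\Psi$. On each
piece, the stable complex structure is that of $F$ or $C$ plus a trivial summand.
On both copies of $C\times I$, the $Z'$-structure is homotopic rel $Y\times I$ to
the one pulled back from $C$. Hence the structures extend over the bordism.
\end{proof}

For Lemma~\ref{imm} we use Gromov's $h$-principle for isotropic immersions into a
contact manifold (\cite{Gr}, \cite[Section 16.1]{EM}). Suppose a map from a
manifold is covered by an isotropic monomorphism into the contact distribution,
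and is a genuine isotropic immersion near a closed subset. Then it can be deformed,
rel that subset and by a $C^0$-small homotopy of the underlying map, to an
isotropic immersion in the same formal class. We apply this to the unit circle
bundle $P$ of $L^l$ over $X$, whose connection is a contact structure. An isotropic
immersion into $P$ is the same as an isotropic immersion into $X$ together with a
flat unit section of $L^l$ along it.

\begin{proof}[Proof of Lemma~\ref{imm}]
The map $P\to Z'$ is $n$-connected, and $C$ is obtained from $\partial W$ by
attaching cells of dimension at most $n$. So the $Z'$-structure of $C$ is
homotopic, rel a collar, to one pulled back by a map $G:C\to P$. This gives a
stable complex isomorphism from $TC$ to the pullback of $TX$. It comes from a
genuine isomorphism, since $U(n)\to U$ is $2n$-connected. We now realize these data
one handle at a time. By Weinstein homotopy, we order the handles of $C$ by index,
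and we make them thinner whenever necessary. By general position, we also assume
that the cocores of the $n$-handles of $W$ run out to $\partial W$.

First consider a handle of index less than $n$, and suppose that $W$ and the
preceding handles have been embedded in $X$, together with the section $\sigma$.
Their union retracts onto a complex of dimension at most $n$. So the interior of
the new core can be pushed off this union by a homotopy. The $h$-principle makes
the core an isotropic disk in $P$, agreeing with the given cone near its boundary.
Generically its projection to $X$ is embedded. The homotopy of monomorphisms
carries along the framing of the symplectic normal bundle. By the isotropic
neighborhood theorem, we obtain an embedding of a thin handle, over which $\sigma$
extends and gives the standard Liouville form. After these steps we have embedded a
Weinstein domain $W'\supset W$, containing all subcritical handles of $C$.

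Let $A$ be the disjoint union of the cores of the $n$-handles of $C$. Make the
projection of $G|A$ transverse to the skeleton of $W'$, rel a collar of
$\partial A$. Away from that collar it meets only the cores of $n$-handles of $W$,
in finitely many points. Pushing outward along the Liouville flow, we arrange that
the interior of $A$ meets $W'$ only in finitely many \emph{crossing disks}, each
mapped diffeomorphically onto a parallel copy of a cocore of $W$. These copies can
be chosen to be disjoint Lagrangian disks, conical near their boundaries. (In a
cotangent neighborhood of the cocore, take the graphs of small distinct multiples
of $dH$. Here $H$ has no critical points, and near the boundary it is homogeneous
of degree 1 under the Liouville flow.) By general position, their boundaries avoid
the attaching regions of the handles of $C$. On each copy, $\lambda$ has a primitive
that vanishes near the boundary. So the copy has a Legendrian lift to $P$ that
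agrees with $\sigma$ near the boundary. Since disks are contractible, and both the
circle and $U(n)$ are connected, we can deform the formal data to agree with these
lifts on the crossing disks.

Let $A^\circ$ be the complement in $A$ of the interiors of the crossing disks. Apply
the $h$-principle to $A^\circ$, rel a collar of its boundary, in the part of $P$
lying over $X-W'$. We obtain a Legendrian immersion of $A$ in the prescribed formal
class. Its projection is a Lagrangian immersion, which we may assume has only
finitely many transverse double points, all lying outside $W'$. A small Legendrian
perturbation of one branch arranges that the two lifts at each double point differ
by a root of unity. Hence, for some multiple $j$ of $l$, the flat section descends
to a flat section of $L^j$ over the image of $A^\circ$, agreeing with
$\sigma^{j/l}$ at the boundary.

The image of $A^\circ$ is an immersed Lagrangian outside $W'$, with embedded
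Legendrian boundary. Choose a Morse function on $A^\circ$ that increases inward
from the boundary and has local minima at the preimages of the double points. It
makes a thin neighborhood of the union of $W'$ with this image into a Weinstein
domain $W\cup K$, whose Liouville form extends that of $W'$ and vanishes on the
Lagrangian. This domain is obtained by attaching to $W'$ the cotangent bundle of
$A^\circ$, plumbed to itself at the double points. The connection on $L^j$ differs
from the one defined by this Liouville form by a flat connection. The latter has a
parallel section on $W'$ and along the Lagrangian, hence on $W\cup K$. This is the
required $\sigma_K$.

By the Lagrangian neighborhood theorem, the immersion of $A$ extends to a symplectic
immersion of sufficiently thin $n$-handles. This completes the map $\iota$, and (1)
holds by construction. The map fails to be injective only near the double points,
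and near the crossing disks, where a handle passes through $W$. In each case just
two sheets overlap. Define $h$ to be 0 near $W'$ and 1 near the crossing disks. At
each double point, let it be 0 near one preimage and 1 near the other. Extend it
smoothly over $A$, and then over the handles. Its reduction mod 1 vanishes near all
overlaps, so for thin enough handles it is pulled back from a map
$\theta:W\cup K\to\R/\Z$ that vanishes near $W$. Properties (2) and (3) follow.
\end{proof}

\end{document}
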